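\documentclass[12pt]{article}
\usepackage{amsmath, amsfonts, amssymb}
\newcommand{\dal}{\square}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\jb}[1]{\left\langle #1 \right\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\RealPart}{Re}
\DeclareMathOperator{\ImPart}{Im}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}
\begin{document}
\title{Modified Scattering for the Maxwell-Schr\"odinger and Maxwell-Pauli Equations in Three Space Dimensions}
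\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for the Maxwell-Schr\"odinger and Maxwell-Pauli equations in three space dimensions, with a small localized wave function and a localized electromagnetic field of arbitrary size. We prove that the solution is global, that the wave function decays at the free rate in $L^a$ for $2\le a<6$, and that it is asymptotic in $L^2$ to a free profile with an explicit logarithmic phase correction. For the Maxwell-Schr\"odinger equations, such behavior has been known for solutions constructed from data at $t=\infty$. For the Maxwell-Pauli equations, the global existence of smooth solutions also appears to be new. The proof uses an observation from Katayama's treatment of coupled wave and Klein-Gordon equations.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
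This paper is concerned with the large time behavior of solutions to
\begin{equation}\label{System}
i\pa_t u=\tfrac12\cL_A u+\phi u,\qquad \dal A=Pj,\qquad \nabla\cdot A=0
\end{equation}
in $(1,\infty)\times\R^3$, with the initial condition
\begin{equation}\label{Data}
u=u_0,\quad A=a_0,\quad \pa_tA=a_1\quad\text{at } t=1.
\end{equation}
The initial time $t=1$ is chosen only to simplify formulas. The wave function $u$ takes values in $\C^2$, and the vector potential $A$ takes values in $\R^3$. We write $\dal=\pa_t^2-\Delta$, and $P$ is the orthogonal projection onto divergence free vector fields. The remaining quantities are
\begin{gather*}
\nabla_A=\nabla-iA,\qquad \cL_A=-\nabla_A\cdot\nabla_A-\kappa\,\sigma\cdot\curl A,\\
\rho=|u|^2,\qquad \phi=\frac{1}{4\pi|x|}*\rho,\qquad
j=\ImPart(u^*\nabla_Au)+\frac{\kappa}{2}\curl(u^*\sigma u),
\end{gather*}
where $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ are the Pauli matrices and $\kappa\in\{0,1\}$. For $\kappa=0$, \eqref{System} is the Maxwell-Schr\"odinger system in the Coulomb gauge, and $u$ may be taken scalar. For $\kappa=1$ we have $\cL_A=-(\sigma\cdot\nabla_A)^2$, and \eqref{System} is the Maxwell-Pauli system. In both cases $\pa_t\rho+\nabla\cdot j=0$, and the fields $E=-\pa_tA-\nabla\phi$ and $B=\curl A$ satisfy
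\begin{equation}\label{Maxwell}
\pa_tE=\curl B-j,\quad \pa_tB=-\curl E,\quad \nabla\cdot E=\rho,\quad \nabla\cdot B=0.
\end{equation}

We begin with what is known for $\kappa=0$. Local smooth solutions were constructed by Nakamitsu-Tsutsumi~\cite{NT}, and global weak solutions by Guo-Nakamitsu-Strauss~\cite{GNS}. Global well-posedness is due to Nakamura-Wada~\cite{NW2} for regular data, and to Bejenaru-Tataru~\cite{BT} in the energy space. These results give no decay. The interaction is of long range, so a logarithmic correction of the phase is expected, as for the Hartree equation (see Hayashi-Naumkin~\cite{HN}). Solutions with this behavior were constructed by Y.~Tsutsumi~\cite{Tsu}, Shimomura~\cite{Shi}, and Ginibre-Velo~\cite{GV1, GV2, GV3}, in the end with no restriction on their size. These works solve the {\it final state problem}: the asymptotic profile is prescribed, and the equations are solved backward from $t=\infty$. As far as we know, it has remained open whether solutions to the {\it Cauchy problem} behave in this way, even for small data.

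Less is known for $\kappa=1$. Kieffer~\cite{Kie} obtained global weak solutions for a many-body version of the system. We know of no result on global smooth solutions to \eqref{System} in this case.

For relativistic matter the Cauchy problem is much better understood. We refer to Flato-Simon-Taflin~\cite{FST} and Herr-Ifrim-Spitz~\cite{HIS} for the Maxwell-Dirac equations, to Psarelli~\cite{Psa} and Klainerman-Wang-Yang~\cite{KWY} for the massive Maxwell-Klein-Gordon equations, and to Borges~\cite{Bor} for a Dirac-wave system. Fang-Wang-Yang~\cite{FWY} allow a large Maxwell field in the Klein-Gordon case. Those systems are Lorentz invariant, and their matter travels more slowly than light. Neither is true for \eqref{System}. The two equations have different boosts and different scalings, and part of the wave function travels along the light cone, where $E$ and $B$ decay only like $t^{-1}$. The second difficulty is also present in the Zakharov system and its variants, treated by Hani-Pusateri-Shatah~\cite{HPS} and Beck-Pusateri-Sosoe-Wong~\cite{BPSW}. There the source of the wave equation carries derivatives, and the solutions scatter without a phase correction.

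Katayama~\cite{Kat} dealt with a milder conflict of symmetries, the one between wave and Klein-Gordon equations. His idea is to commute only with vector fields that are admissible for the massive component, and to replace the missing ones by two other tools. The first is a weighted sup-norm estimate taken from the fundamental solution of the wave equation. The second is the observation that a wave whose source has a {\it divergence structure} is as good as a derivative of a wave. The remaining bad term is removed by a change of unknowns.

Our argument for \eqref{System} has similar ingredients, and uses his observation on the divergence structure. Our purpose is to determine the asymptotic behavior for the Cauchy problem with a small wave function and a large field.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Main Result and Examples}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We write $\|\cdot\|_a$ for the norm of $L^a(\R^3)$, and $\cS$ for the Schwartz class. We also put
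$$
\jb{x}=\sqrt{1+|x|^2},\quad \omega=\sqrt{-\Delta},\quad \pa=(\pa_t,\nabla),\quad \ell=\ell(t)=1+\log t,\quad N=100.
$$
No attempt is made to lower $N$.

To describe the phase correction, let $\psi=\psi(y)$ satisfy $\jb{y}|\psi|^2\in L^{6/5}$. Think of $|\psi|^2$ as a distribution of charges that leave the origin at time $0$ with velocities $y$. Their current is $j_\psi(\nu,x)=\nu^{-4}x\,|\psi(x/\nu)|^2$, and their potentials at time $1$ are
\begin{equation}\label{DefPot}
\phi_\psi=\frac{1}{4\pi|y|}*|\psi|^2,\qquad
A_\psi=\int_0^1\frac{\sin\bigl((1-\nu)\omega\bigr)}{\omega}\,Pj_\psi(\nu)\,d\nu.
\end{equation}
Here $\phi_\psi\in L^6$. The integral converges in $L^2$, because $L^{6/5}\subset\dot H^{-1}$ and $\|j_\psi(\nu)\|_{6/5}=\nu^{-1/2}\|y|\psi|^2\|_{6/5}$. We set
$$
\Lambda_\psi(y)=\phi_\psi(y)-y\cdot A_\psi(y).
$$

\begin{theorem}\label{Main}
Let $\kappa\in\{0,1\}$ and $M_0>0$. There are positive constants $\ve_0$ and $C$, depending only on $M_0$, with the following property. Suppose that $u_0,a_0,a_1\in\cS$, that $\nabla\cdot a_0=\nabla\cdot a_1=0$, and that
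$$
\|\jb{x}^4a_0\|_{H^N}+\|\jb{x}^4a_1\|_{H^{N-1}}\le M_0,\qquad
\|u_0\|_{H^N}+\|\jb{x}^Nu_0\|_2\le\ve\le\ve_0.
$$
Then \eqref{System}--\eqref{Data} has a unique solution with $u\in C^1([1,\infty);\cS)$ and $A\in C^2([1,\infty);H^\infty)$. The following statements hold for $t\ge1$.
\begin{enumerate}
\item[{\rm (i)}] We have $\|E(t)\|_\infty+\|B(t)\|_\infty\le Ct^{-1}$, and
$$
\|u(t)\|_a\le C_a\,\ve\,t^{-3(1/2-1/a)},\qquad 2\le a<6,
$$
where $C_a$ depends only on $a$ and $M_0$.
\item[{\rm (ii)}] There is a function $\psi$ with $\|\psi\|_2=\|u_0\|_2$ and $\jb{y}|\psi|^2\in L^{6/5}$ such that
$$
\Bigl\|u(t)-(it)^{-3/2}\exp\Bigl(\frac{i|x|^2}{2t}-i\Lambda_\psi\Bigl(\frac xt\Bigr)\log t\Bigr)\psi\Bigl(\frac xt\Bigr)\Bigr\|_2\le C\ve\,t^{-1/6}.
$$
\item[{\rm (iii)}] There is a finite energy solution $A^+$ of $\dal A^+=0$ such that
$$
\|\pa(A-A^+)(t)\|_2\le Ct^{-1/2}.
$$
Moreover $\|tA(t,t\,\cdot)-A_\psi\|_2\le Ct^{-1/3}$.
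\end{enumerate}
\end{theorem}

The rate for $u$ in (i) is optimal, since the proof shows that $t^{3(1/2-1/a)}\|u(t)\|_a$ converges to $\|\psi\|_a$. We do not obtain the free rate for $a\ge6$. In particular, our uniform bound is $\|u(t)\|_\infty\le C\ve t^{-101/100}$, while $t^{-3/2}$ is expected. Large wave functions are not covered.

\begin{example}[The Maxwell-Schr\"odinger equations]
\normalfont
For $\kappa=0$, global existence is known from \cite{NW2}, and the new assertions are (i)--(iii). The hypotheses parallel those of \cite{GV2} for the final state problem, where the field is large and the wave function is small. No condition is imposed on the part of $u$ that moves with the speed of light. The potential $A_\psi$ in \eqref{DefPot} is the retarded one, as is natural for localized Cauchy data.
\end{example}

\begin{example}[The Maxwell-Pauli equations]
\normalfont
For $\kappa=1$, the theorem includes the global existence of smooth solutions. The matrix potential $\sigma\cdot B$ has in general the borderline size $t^{-1}$, and it is not small. Nevertheless the correction $\Lambda_\psi$ is scalar and depends only on $|\psi|^2$. Thus the spin undergoes no long range precession.
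\end{example}

The only weighted vector field that we apply to $u$ is the Galilean boost $J_A=x+it\nabla_A$. The growth of $\|J_Au\|_2$ is governed by
\begin{equation}\label{DefF}
F=tE+x\times B,
\end{equation}
which is $t$ times the Lorentz force on a particle with velocity $x/t$. Near the light cone, the two terms in \eqref{DefF} need not decay separately. However, $\dal F$ has exactly the divergence structure considered in \cite{Kat} (Lemma~\ref{Force}), so that $F$ decays like a wave. A weighted sup-norm estimate (Lemma~\ref{Sup}) gives the sharp decay of $E$, which controls the Sobolev norms of $u$. The long range potential is removed by the change of unknowns \eqref{Defv}.

Several other ingredients come from earlier work. The variables $(t,x/t)$, the phase correction, and the use of Strichartz estimates for the field appear in \cite{GV1, GV2, GV3}. Those papers also exploit the good behavior of $x\cdot A$, which is closely related to that of $F$. The transformation \eqref{Defv} is a passage to the radial (Cronstr\"om) gauge, used in \cite{Psa}. The role of $F$ for massive charged fields is stressed in \cite{FWY}. Measuring regularity by powers of the magnetic Hamiltonian follows Nakamura-Wada~\cite{NW1}.

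Theorem~\ref{Main} is proved in Section~5, after the preparations in Sections~3 and 4.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary Results}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Throughout the paper we fix
$$
p=\frac{16}{3},\qquad q=\frac{16}{5},\qquad\text{so that}\quad \frac1p+\frac1q=\frac12.
$$
We will use the embeddings $H^{15/16}\subset L^p$, $W^{1,q}\subset L^\infty$, and $W^{1,3/2}\subset H^{1/2}$. In this section $\pa^\alpha$ and $\pa^\beta$ denote spatial derivatives.

\begin{lemma}\label{Interp}
Let $\mu=\mu(x)\ge1$ satisfy $|\nabla\mu|\le2$. For integers $k\ge1$ and $0\le m\le k$, and for $|\alpha|\le k-m$, we have
$$
\|\mu^m\pa^\alpha f\|_2\le C_k\|\mu^kf\|_2^{m/k}\|f\|_{H^k}^{1-m/k}.
$$
\end{lemma}
{\it Proof.} On a unit cube $Q$, the weight $\mu$ is comparable to a constant, and
$\|f\|_{H^{k-m}(Q)}\le C\|f\|_{L^2(Q)}^{m/k}\|f\|_{H^k(Q)}^{1-m/k}$. We sum over a tiling of $\R^3$ and apply the H\"older inequality. \eop

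Put $\cD_A=\nabla_A$ if $\kappa=0$, and $\cD_A=\sigma\cdot\nabla_A$ if $\kappa=1$. For any real vector fields $A$ and $A'$, we have
\begin{equation}\label{Dprop}
\cL_A=\cD_A^*\cD_A,\qquad \|\cD_0f\|_2=\|\nabla f\|_2,\qquad |(\cD_A-\cD_{A'})f|=|A-A'|\,|f|.
\end{equation}
We write $K_A=1+\cL_A$, so that $K_A\ge1$.

\begin{lemma}\label{Tame}
Let $k\ge4$ be even, and let $u$, $A$, $\nabla\phi$ be $C^1$ in time with values in $H^\infty$. Here $A$ and $\phi$ are real and $\phi$ is bounded, but they are otherwise arbitrary. Put $E=-\pa_tA-\nabla\phi$. Then
\begin{align}
\|j\|_{H^{k-1}}&\le C_k\bigl(1+\|\nabla A\|_{H^{k-2}}\bigr)\|u\|_\infty\|u\|_{H^k}
\label{TameJ0}
\end{align}
and, with $C$ depending only on $k$ and a bound for $\|A\|_\infty$,
\begin{align}
\|j\|_{H^{k-1}}&\le C\|u\|_\infty\|u\|_{H^k}+C\|\nabla A\|_{H^{k-2}}\|u\|_\infty^2,\label{TameJ}\\
\bigl\|K_A^{k/2}u-(1-\Delta)^{k/2}u\bigr\|_2&\le C\|u\|_{H^{k-1}}+C\|\nabla A\|_{H^{k-2}}\|u\|_\infty.\label{TameK}
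\end{align}
If moreover $i\pa_tu=\frac12\cL_Au+\phi u$, then $\|u\|_2$ is constant, and
\begin{align}
\frac{d}{dt}\bigl\|K_A^{k/2}u\bigr\|_2&\le C\|E\|_\infty\|u\|_{H^{k-1}}\nonumber\\
&\quad+C\bigl(\|E\|_{H^{k-1}}+\|E\|_\infty\|\nabla A\|_{H^{k-2}}\bigr)\|u\|_\infty,\label{TameE}\\
\frac{d}{dt}\|\mu^ku\|_2^{1/k}&\le C\|u\|_{H^k}^{1/k}\label{TameW}
\end{align}
for every bounded, time independent weight $\mu$ as in Lemma~\ref{Interp}.
\end{lemma}
{\it Proof.} We use Moser's inequality
$$
\|\pa^{\alpha_1}f_1\cdots\pa^{\alpha_l}f_l\|_2\le C\sum_{b=1}^l\|\nabla^nf_b\|_2\prod_{c\ne b}\|f_c\|_\infty,\qquad n=\sum_b|\alpha_b|\ge1.
$$
When $n=0$, we put a factor $u$ in $L^2$ and the other factors in $L^\infty$. This gives \eqref{TameJ}. It also gives \eqref{TameJ0}, since $\|A\|_\infty\le C\|\nabla A\|_{H^1}$.

The operator $K_A^{k/2}$ is a polynomial of degree $k$ in the components of $\nabla_A$, with constant matrix coefficients. Hence the difference in \eqref{TameK} is a sum of products of derivatives of $A$ and one derivative of $u$, of total order at most $k-1$. This proves \eqref{TameK}.

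Next we have
$$
\bigl(i\pa_t-\phi-\tfrac12\cL_A\bigr)K_A^{k/2}u=\bigl[i\pa_t-\phi,K_A^{k/2}\bigr]u,\qquad [i\pa_t-\phi,\nabla_A]=-E.
$$
So the right-hand side of the first identity is a sum of products of one derivative of $E$, one derivative of $u$, and possibly derivatives of $A$. The total order is at most $k-1$, and \eqref{TameE} follows.

Finally $\pa_t|u|^2=-\nabla\cdot\ImPart(u^*\nabla_Au)$. By Lemma~\ref{Interp},
$$
\frac{d}{dt}\|\mu^ku\|_2^2\le C\|\mu^ku\|_2\|\mu^{k-1}\nabla_Au\|_2\le C\|\mu^ku\|_2^{2-1/k}\|u\|_{H^k}^{1/k},
$$
which is \eqref{TameW}. \eop

By \eqref{TameK}, interpolation, and $K_A\ge1$, we have
\begin{equation}\label{Equiv}
C^{-1}\|u\|_{H^N}\le\bigl\|K_A^{N/2}u\bigr\|_2\le C\|u\|_{H^N},
\end{equation}
where $C$ depends only on a bound for $\|\nabla A\|_{H^{N-2}}$.

For $\kappa=0$ the local theory is well known \cite{NT, NW1}. We give a proof that also covers $\kappa=1$. Put
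$$
n_k[u,A]=\|u\|_{H^k}+\|A\|_{H^k}+\|\pa_tA\|_{H^{k-1}}.
$$

\begin{lemma}\label{Local}
Let $u_0\in\cS$, and let $a_0,a_1\in H^\infty$ be divergence free. Then \eqref{System}--\eqref{Data} has a unique maximal solution with $u\in C^1([1,T^*);\cS)$ and $A\in C^2([1,T^*);H^\infty)$. If $T^*<\infty$, then $n_N[u,A]$ is unbounded on $[1,T^*)$.
\end{lemma}
{\it Proof.} Given a pair $(u',A')$ that takes the data \eqref{Data}, define $(u,A)$ by the linear equations
$$
i\pa_tu={\mathcal H}'u,\quad {\mathcal H}'=\tfrac12\cL_{A'}+\phi[u'],\qquad \dal A=Pj[u',A'],
$$
with the same data. The coefficients are smooth and bounded and ${\mathcal H}'$ is symmetric, so these equations are solvable in $H^\infty$. We iterate, starting from $u'=u_0$ and the free wave $A'$.

Let $r_0$ be the value of $n_N$ for the data. Suppose that $n_N[u',A']\le r$ on $I=[1,1+\delta]$, where $r\ge1$ and $\delta r\le1$. Then $\|A'\|_{H^{N-1}}\le r_0+1$, so the constant in \eqref{Equiv} depends only on $r_0$. By \eqref{TameJ}, \eqref{TameE}, and the energy inequality for $\dal$,
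$$
n_N[u,A]\le C(r_0)e^{C(r)\delta}+C(r)\delta\quad\text{on } I.
$$
Thus we can choose $r$ and $\delta$, depending only on $r_0$, such that $n_N\le r$ on $I$ for all iterates.

For even $k>N$, the bounds \eqref{TameJ}--\eqref{TameE} are linear in the highest norms. We also have $\|A'(t)\|_{H^{k-1}}\le\|a_0\|_{H^{k-1}}+\int_1^tn_k[u',A']\,ds$. Hence
$$
n_k[u,A](t)\le C_k+C_k\int_1^t\bigl(n_k[u,A]+n_k[u',A']\bigr)ds,
$$
with $C_k$ depending on $k$, $r$, and the data. By induction, the iterates are bounded on $I$ in each $n_k$.

Now take two iterates $(u_b',A_b')$, $b=1,2$, with images $(u_b,A_b)$. Put
$$
d=n_2[u_1-u_2,A_1-A_2]+\|\pa_t(u_1-u_2)\|_2,
$$
and define $d'$ in the same way from the primed pairs. The currents differ by at most $Cd'$ in $H^1$. So the part of $d$ that involves $A_1-A_2$ is at most $C\int_1^td'\,ds$. The function $z=u_1-u_2$ solves
$$
(i\pa_t-{\mathcal H}_1')z=S:=({\mathcal H}_1'-{\mathcal H}_2')u_2.
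$$
Here $S(1)=0$, $z(1)=\pa_tz(1)=0$, and $\|S\|_2+\|\pa_tS\|_2\le Cd'$. Differentiating the equation in $t$, and using $\|(\pa_t{\mathcal H}_1')z\|_2\le Cd$, we get
$$
\|z\|_2+\|\pa_tz\|_2+\|S\|_2\le C\int_1^t(d+d')\,ds.
$$
By ellipticity, $\|z\|_{H^2}$ is bounded by a constant times the left-hand side. Therefore $d\le C\int_1^t(d+d')\,ds$. This gives uniqueness, and convergence of the iterates in $n_2$, hence in every $n_k$. Since $\delta$ depends only on $r_0$, the continuation criterion follows.

Finally we apply \eqref{TameW} with $\mu=\jb{x}/\jb{\theta x}$ and let $\theta\to0$. This shows that $u(t)$ stays in $\cS$, and that \eqref{TameW} also holds for $\mu=\jb{x}$. \eop

We turn to the wave equation. Let $W[f]$ be the solution of $\dal W=f$ with zero data at $t=1$. As observed in \cite[Section 3]{Kat}, if $\dal\varphi=\sum_{a=0}^3\pa_a\Psi_a$ with $\pa_0=\pa_t$, then
\begin{equation}\label{Div}
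\varphi=\varphi_{\rm f}+\sum_{a=0}^3\pa_aW[\Psi_a],
\end{equation}
where $\varphi_{\rm f}$ is the free wave with data $\bigl(\varphi,\pa_t\varphi-\Psi_0\bigr)$ at $t=1$. We need two estimates for $\pa W$.

The first is the Strichartz estimate
\begin{equation}\label{Str0}
\|e^{\pm it\omega}g\|_{L^p(\R;L^q)}\le C\|g\|_{\dot H^{3/8}}
\end{equation}
(see \cite{GVS}). Together with the Minkowski inequality, it yields
\begin{equation}\label{Str}
\|\pa W[f]\|_{L^p(1,T;L^q)}\le C\int_1^T\|f(s)\|_{\dot H^{3/8}}\,ds.
\end{equation}

The second is a weighted sup-norm estimate. It replaces the estimates of John~\cite{Joh} and Kubota-Yokoyama~\cite{KY} used in \cite{Kat}, which require pointwise bounds on the source. We write $\cM_\tau g(x)$ for the mean of $g$ over the sphere with center $x$ and radius $\tau$. Every sphere meets a ball of radius $\lambda$ in a set of area at most $C\lambda^2$. Summing over dyadic balls, we get
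\begin{equation}\label{Sphere}
\int_{|x'-x|=\tau}\jb{x'/\lambda}^{-3}dS_{x'}\le C\min\{\tau,\lambda\}^2.
\end{equation}

\begin{lemma}\label{Sup}
Let $f\in C([1,T];\cS)$. For $1\le t\le T$ we have
$$
\|\pa W[f](t)\|_\infty\le Ct^{-1}\sup_{1\le s\le t}s^{19/10}\,n(s),\qquad n(s)=\bigl\|\jb{x/s}\nabla f(s)\bigr\|_{W^{1,3/2}}.
$$
\end{lemma}
{\it Proof.} With $\tau=t-s$, Kirchhoff's formula gives
$$
|\pa W[f](t,x)|\le C\int_1^t\bigl(\cM_\tau|f(s)|+\tau\cM_\tau|\nabla f(s)|\bigr)(x)\,ds.
$$
Integrating along rays, we find
$$
\cM_\tau|f|(x)\le C\int_{|z|\ge\tau}\frac{|\nabla f(x+z)|}{|z|^2}\,dz\le C\min\bigl\{\tau^{-1}\|\nabla f\|_{3/2},\ \tau^{-1/2}\|\nabla f\|_2\bigr\}.
$$
In the same way, the norm of a function in $L^{3/2}$ of any sphere is at most an absolute constant times its norm in $W^{1,3/2}(\R^3)$. So the H\"older inequality and \eqref{Sphere} give
$$
\tau\cM_\tau|\nabla f(s)|(x)\le C\tau^{-1}\min\{\tau,s\}^{2/3}n(s).
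$$
Both terms are therefore at most $Cs^{2/3}\tau^{-1/2}\jb{\tau}^{-1/2}n(s)$. Since $19/10-2/3=37/30>1$, it remains to note that
$$
\int_1^ts^{-37/30}(t-s)^{-1/2}\jb{t-s}^{-1/2}ds\le Ct^{-1}.
$$
This completes the proof. \eop

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Structure of the Lorentz Force}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $(u,A)$ be a solution as in Lemma~\ref{Local}, and let $F$ be given by \eqref{DefF}. We first show that $F$ falls under \eqref{Div}.

\begin{lemma}\label{Force}
We have
\begin{equation}\label{BoxF}
\dal F=\pa_t(x\rho-tj)+\nabla(x\cdot j-t\rho)+\sum_{k=1}^3\pa_k(x\,j_k-x_k\,j).
\end{equation}
\end{lemma}
{\it Proof.} From \eqref{Maxwell} we obtain
\begin{equation}\label{BoxEB}
\dal E=-\nabla\rho-\pa_tj,\qquad \dal B=\curl j.
\end{equation}
Since $\dal(tE)=t\dal E+2\pa_tE$ and $\dal(x\times B)=x\times\dal B-2\curl B$, it follows that
$$
\dal F=-t\nabla\rho-t\pa_tj+x\times\curl j-2j.
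$$
On the other hand, $\pa_t\rho=-\nabla\cdot j$. So the three terms on the right-hand side of \eqref{BoxF} equal
$$
-x\,\nabla\cdot j-j-t\pa_tj,\qquad j+\sum_kx_k\nabla j_k-t\nabla\rho,\qquad x\,\nabla\cdot j-2j-(x\cdot\nabla)j,
$$
respectively. Their sum is $\dal F$, because $x\times\curl j=\sum_kx_k\nabla j_k-(x\cdot\nabla)j$. \eop

Next we remove the long range potential. With $y=x/t$, we define
\begin{gather}
V(t,y)=\phi(t,ty)-y\cdot A(t,ty),\qquad \Theta(t,y)=\int_1^tV(s,y)\,ds,\nonumber\\
u(t,x)=(it)^{-3/2}\exp\Bigl(\frac{i|x|^2}{2t}-i\Theta(t,y)\Bigr)v(t,y),\label{Defv}\\
\cA(t,y)=tA(t,ty)+\nabla_y\Theta(t,y),\qquad G(t,y)=F(t,ty).\nonumber
\end{gather}
All derivatives of $\Theta$ grow at most linearly in $y$, so $v(t)\in\cS$. Derivatives and norms of $v$, $\cA$, and $G$ are always taken in $y$.

\begin{lemma}\label{Profile}
We have
\begin{equation}\label{Eqv}
i\pa_tv=\frac1{2t^2}\cL_\cA v,\qquad \pa_t\cA=-G,\qquad \cA(1)=a_0.
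\end{equation}
Moreover $\rho=t^{-3}|v|^2$, and $\widetilde{\jmath}:=j-(x/t)\rho$ satisfies
\begin{equation}\label{Dens}
|\widetilde{\jmath}\,|+|\nabla_x\rho|\le Ct^{-4}|v|\,|\nabla_\cA v|.
\end{equation}
\end{lemma}
{\it Proof.} Put $w=e^{-i\Theta}v$ and $b(t,y)=tA(t,ty)$. In passing from $u$ to $w$, we have the correspondences
$$
\nabla_A\ \leftrightarrow\ iy+t^{-1}\nabla_b,\qquad
i\pa_t\ \leftrightarrow\ i\pa_t-\frac it\Bigl(y\cdot\nabla_y+\frac32\Bigr)+\frac{|y|^2}2,
$$
and $B=t^{-2}\curl_yb$. Hence $i\pa_tw=(2t^2)^{-1}\cL_bw+Vw$. Since $e^{i\Theta}\nabla_be^{-i\Theta}=\nabla_\cA$, the equation for $v$ follows. Next,
$$
\pa_tb=A+t\pa_tA+(x\cdot\nabla)A,\qquad \nabla_yV=t\nabla\phi-A-\sum_kx_k\nabla A_k,
$$
and their sum is $-tE-x\times B$. Finally, \eqref{Dens} follows from
\begin{align*}
\ImPart(u^*\nabla_Au)&=y\rho+t^{-4}\ImPart(v^*\nabla_\cA v),\\
\nabla_x(u^*Su)&=2t^{-4}\RealPart(v^*S\nabla_\cA v),
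\end{align*}
where $S$ is any constant Hermitian matrix. \eop

Note that $\|\nabla_\cA v\|_2=\|J_Au\|_2$. The next lemma concerns only the linear equation \eqref{Eqv}, and it requires no smallness of $G$.

\begin{lemma}\label{Linear}
Suppose that $\|v(1)\|_{H^2}\le\delta$ and $\|a_0\|_{W^{1,q}}\le M_1$, and that
\begin{equation}\label{HypG}
\int_1^t\|G(s)\|_q\,ds\le M_1\ell^{16},\qquad \int_1^t\|\nabla G(s)\|_q\,ds\le M_1t^{39/40}
\end{equation}
for $1\le t\le T$. Then, for $1\le t\le t'\le T$ and $0\le\theta<1$,
\begin{gather}
\|v(t)\|_p\le C\delta,\qquad \|\nabla v(t)\|_2+\|\nabla_\cA v(t)\|_2\le C\delta\ell^{16},\label{Lin1}\\
\|v(t')-v(t)\|_{H^\theta}\le C_\theta\,\delta\,t^{-(1-\theta)/2}\ell^{32},\label{Lin2}\\
\|v(t)\|_\infty\le C\delta\,t^{39/80}\ell^{16}.\label{Lin3}
\end{gather}
The constants depend only on $M_1$, and on $\theta$ where indicated.
\end{lemma}
{\it Proof.} By \eqref{Eqv} and \eqref{HypG},
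\begin{equation}\label{BoundA}
\|\cA\|_q\le C\ell^{16},\qquad \|\cA\|_\infty+\|\nabla\cA\|_q\le Ct^{39/40}.
\end{equation}
Also $\|v\|_2\le\delta$. Put $m(t)=\sup_{1\le s\le t}\|v(s)\|_p$. Since $\RealPart(\pa_tv,\cL_\cA v)_{L^2}=0$, we obtain from \eqref{Dprop} that
$$
\frac d{dt}\|\cD_\cA v\|_2\le\|Gv\|_2\le\|G\|_q\|v\|_p.
$$
Using \eqref{Dprop} again, together with $\|\cA v\|_2\le\|\cA\|_q\|v\|_p$, we get
\begin{equation}\label{H1}
\|\cD_\cA v\|_2+\|\nabla v\|_2+\|\nabla_\cA v\|_2\le C\bigl(\delta+\ell^{16}m(t)\bigr).
\end{equation}
The Gagliardo-Nirenberg inequality now gives $m\le C\delta^{1/16}(\delta+\ell^{16}m)^{15/16}$. By Young's inequality,
\begin{equation}\label{Rough}
m(t)\le C\delta\ell^{240}.
\end{equation}

For any test function $g$ we have $\|\cD_\cA g\|_2\le C(1+\|\cA\|_q)\|g\|_{H^1}$. Therefore
$$
\|\pa_tv\|_{H^{-1}}\le Ct^{-2}(1+\|\cA\|_q)\|\cD_\cA v\|_2\le Ct^{-2}\ell^{32}\bigl(\delta+m(t)\bigr).
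$$
We integrate this in time and interpolate with \eqref{H1}. For $t\le t'\le\min\{2t,T\}$, the result is
\begin{equation}\label{Dyadic}
\|v(t')-v(t)\|_{H^\theta}\le Ct^{-(1-\theta)/2}\ell^{32}\bigl(\delta+m(t')\bigr).
\end{equation}
Take $\theta=15/16$, insert \eqref{Rough}, and sum over dyadic intervals. The series converges, so $m\le C\delta$. Now \eqref{H1} gives \eqref{Lin1}, and a second summation of \eqref{Dyadic} gives \eqref{Lin2}.

To prove \eqref{Lin3}, we apply $\cL_\cA$ to the equation:
$$
\Bigl(i\pa_t-\frac1{2t^2}\cL_\cA\Bigr)\cL_\cA v=i(\pa_t\cL_\cA)v,\qquad
|(\pa_t\cL_\cA)v|\le2|G|\,|\nabla_\cA v|+C|\nabla G|\,|v|.
$$
By \eqref{Lin1}, the source is at most $C\delta\ell^{16}\|G\|_{W^{1,q}}$ in $L^2$. Hence $\|\cL_\cA v\|_2\le C\delta t^{39/40}\ell^{16}$. Since
$$
|\Delta v|\le|\cL_\cA v|+C|\cA|\bigl(|\nabla v|+|\nabla_\cA v|\bigr)+C|\nabla\cA|\,|v|,
$$
\eqref{BoundA} and \eqref{Lin1} give the same bound for $\|\Delta v\|_2$. We conclude by Agmon's inequality $\|v\|_\infty^2\le C\|\nabla v\|_2\|\Delta v\|_2$. \eop

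%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{Main}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $(u,A)$ be the maximal solution given by Lemma~\ref{Local}, and let $\ve\le1$. In this section, $C$ denotes constants that depend only on $M_0$. We put $\mu=\jb{x/t}$, and
\begin{align*}
\cN(t)={}&\ell^{-N}\bigl(\|u\|_{H^N}+\|\mu^Nu\|_2\bigr)+t^{101/100}\|u\|_\infty\\
&+\ell^{-16}\|\nabla_\cA v\|_2+\|v\|_p+\|\jb{y}^{50}v\|_2.
\end{align*}
This function is continuous on $[1,T^*)$. Since $v(1)=i^{3/2}e^{-i|y|^2/2}u_0$, Lemma~\ref{Interp} gives $\|v(1)\|_{H^2}\le C\ve$ and $\cN(1)\le C\ve$.

\begin{proposition}\label{Boot}
There is a constant $C_0=C_0(M_0)$ such that, for any $T\in[1,T^*)$, the bound $\cN\le1$ on $[1,T]$ implies $\cN\le C_0\ve$ on $[1,T]$.
\end{proposition}

We prove this in Steps 1--5, where we assume that $\cN\le1$ on $[1,T]$. Steps 1--4 bound the field by constants, and Step 5 recovers the factor $\ve$. The theorem is deduced in Steps 6 and 7.
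\medskip

{\it Step 1: Energy of the Field.}
By \eqref{TameJ0},
$$
\|j\|_{H^{N-1}}\le Ct^{-101/100}\ell^N\bigl(1+\|\pa A\|_{H^{N-1}}\bigr).
$$
The coefficient is integrable in $t$. So the energy inequality for $\dal$ and the Gronwall lemma give a uniform bound for $\|\pa A\|_{H^{N-1}}$. We also have $\|\nabla\phi\|_{H^{N-1}}\le C(\|\rho\|_1+\|\rho\|_{H^{N-2}})\le C$. Thus
\begin{equation}\label{FieldE}
\|\pa A\|_{H^{N-1}}+\|A\|_{W^{N-2,\infty}}+\|E\|_{H^{N-1}}\le C.
\end{equation}

{\it Step 2: Charge and Current.}
The H\"older inequality gives $\|\jb{y}^2v\|_5\le\|v\|_p^{24/25}\|\jb{y}^{50}v\|_2^{1/25}$. Hence
\begin{equation}\label{Sharp}
\|\jb{y}^2v\|_a\le\cN(t)\le1,\qquad 2\le a\le5.
\end{equation}
In particular,
\begin{equation}\label{Rho}
\|\mu^2\rho\|_{3/2}=t^{-1}\|\jb{y}v\|_3^2\le t^{-1}.
\end{equation}

Let $h$ be $\nabla\rho$ or $\widetilde{\jmath}$. Since $\bigl|\nabla|v|\bigr|\le|\nabla_\cA v|$, we have $\|v\|_6\le C\ell^{16}$. So \eqref{Dens} yields
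$$
\|h\|_{3/2}\le Ct^{-2}\|v\|_6\|\nabla_\cA v\|_2\le Ct^{-2}\ell^{32}.
$$
We also have the crude bound
$$
\|\mu^{96}h\|_{3/2}+\|\mu^2h\|_{W^{96,3/2}}\le C\ell^{2N}.
$$
To see this, write $h$ in terms of $u$, $\nabla u$, $A$, and $x/t$. Put one factor $u$, with all the weights, in $L^2$, and the other in $L^6$. Then use Lemma~\ref{Interp} and \eqref{FieldE}.

We interpolate between these two bounds, first in the weight and then in the derivatives:
\begin{align*}
\|\mu^2h\|_{3/2}&\le\|h\|_{3/2}^{47/48}\|\mu^{96}h\|_{3/2}^{1/48},\\
\|\mu^2h\|_{W^{2,3/2}}&\le C\|\mu^2h\|_{3/2}^{47/48}\|\mu^2h\|_{W^{96,3/2}}^{1/48}.
\end{align*}
Because $2(47/48)^2>19/10$, we obtain
\begin{equation}\label{Small}
\|\mu^2\nabla\rho\|_{W^{2,3/2}}+\|\mu^2\,\widetilde{\jmath}\,\|_{W^{2,3/2}}\le Ct^{-19/10}.
\end{equation}

The main part of the current needs a sharper bound. Let $\pi$ be a monomial of degree at most $2$. By \eqref{Sharp}, we have $\|\pi|v|^2\|_2\le C$, and
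$$
\bigl\|\nabla(\pi|v|^2)\bigr\|_{10/7}\le C\|\jb{y}^2v\|_5\bigl(\|\nabla_\cA v\|_2+\|v\|_2\bigr)\le C\ell^{16}.
$$
Now $\dot W^{1,10/7}\subset\dot H^{2/5}$ and $\frac38=\frac{15}{16}\cdot\frac25$. Therefore $\|\pi|v|^2\|_{\dot H^{3/8}}\le C\ell^{15}$. One logarithm has been gained here, and this will allow the argument to close. Returning to the variable $x$, we get
\begin{equation}\label{MainPart}
\|\pi(x/t)\rho\|_{\dot H^{3/8}}\le Ct^{-15/8}\ell^{15}.
\end{equation}

{\it Step 3: Decay of $E$ and $B$.}
We write $\rho_1$, $\phi_1$, $E_1$, $B_1$ for the values at $t=1$. Since $|\rho_1|+|\nabla\rho_1|\le C\jb{x}^{-4}$, we have
\begin{equation}\label{Tail}
|\nabla\phi_1|+|E_1|+|B_1|\le C\jb{x}^{-2},\qquad |\nabla E_1|+|\nabla B_1|\le C\jb{x}^{-3}.
\end{equation}
By \eqref{BoxEB} and \eqref{Div},
$$
E=E_{\rm f}-\nabla W[\rho]-\pa_tW[j],\qquad B=B_{\rm f}+\curl W[j].
$$
The free waves $E_{\rm f}$ and $B_{\rm f}$ have the data $(E_1,\curl B_1)$ and $(B_1,-\curl E_1)$. From \eqref{Sphere} and the H\"older inequality we get
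$$
\cM_\tau\jb{\cdot}^{-3}\le C\jb{\tau}^{-2},\qquad \cM_\tau\jb{\cdot}^{-2}\le C\jb{\tau}^{-4/3}.
$$
So Kirchhoff's formula and \eqref{Tail} give $|E_{\rm f}|+|B_{\rm f}|\le Ct^{-1}$.

Since $j=(x/t)\rho+\widetilde{\jmath}$, it follows from \eqref{Rho} and \eqref{Small} that
$$
\|\mu\nabla\rho\|_{W^{1,3/2}}+\|\mu\nabla j\|_{W^{1,3/2}}\le Ct^{-19/10}.
$$
Lemma~\ref{Sup} now yields
\begin{equation}\label{DecayEB}
\|E(t)\|_\infty+\|B(t)\|_\infty\le Ct^{-1}.
\end{equation}

{\it Step 4: The Lorentz Force.}
We verify \eqref{HypG}. By Lemma~\ref{Force} and \eqref{Div}, we have $F=F_{\rm f}+\sum_a\pa_aW[\Psi_a]$, where the $\Psi_a$ are read off from \eqref{BoxF}. Each component of $\Psi_a$ is a linear combination of terms $t\pi(x/t)\rho$ and $t\pi(x/t)\widetilde{\jmath}_k$, with monomials $\pi$ of degree at most $2$. We use \eqref{Rho}, \eqref{Small}, \eqref{MainPart}, and $W^{1,3/2}\subset\dot H^{3/8}$. They give
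\begin{equation}\label{Source}
\|\Psi_a\|_{\dot H^{3/8}}\le Ct^{-7/8}\ell^{15},\qquad \|\nabla\Psi_a\|_{\dot H^{3/8}}\le Ct^{-9/10}.
\end{equation}

The data of $F_{\rm f}$ are $(f_0,\,f_1-\nabla\phi_1)$, where
$$
f_0=E_1+x\times B_1,\qquad f_1=-a_1+\curl B_1+x\times\curl a_1-x\rho_1.
$$
We have $\|f_0\|_{H^2}+\|f_1\|_{L^1\cap H^1}\le C$. Note that $L^1\cap L^2\subset\dot H^{-5/8}$, and in particular
$$
\|\nabla^2\phi_1\|_{\dot H^{-5/8}}\le C\|\rho_1\|_{\dot H^{-5/8}}\le C.
$$
The Coulomb tail $\nabla\phi_1$ itself is not in $\dot H^{-5/8}$ in general. So we separate its contribution
$$
Z=-\omega^{-1}\sin\bigl((t-1)\omega\bigr)\nabla\phi_1.
$$
By \eqref{Str0}, \eqref{Str}, and \eqref{Source},
\begin{equation}\label{StrF}
\|F-Z\|_{L^p(1,t;L^q)}\le Ct^{1/8}\ell^{15},\qquad \|\nabla F\|_{L^p(1,t;L^q)}\le Ct^{1/10}.
\end{equation}
With $\tau=t-1$, \eqref{Tail} gives
$$
|Z(t,x)|\le C\tau\bigl(\cM_\tau|\cdot|^{-2}\bigr)(x)=\frac{C}{2|x|}\log\frac{|x|+\tau}{\bigl||x|-\tau\bigr|}.
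$$
The right-hand side belongs to $L^q$, and it is homogeneous of degree $-1$ in $(\tau,x)$. Hence $\|Z(t)\|_q\le C(t-1)^{-1/16}$.

By scaling, $\|G\|_q=t^{-15/16}\|F\|_q$ and $\|\nabla G\|_q=t^{1/16}\|\nabla F\|_q$. On $I=[t/2,t]\cap[1,T]$ we apply the H\"older inequality in time, which costs the factor $t^{13/16}$. Then \eqref{StrF} gives
\begin{align*}
\int_Is^{-15/16}\|F-Z\|_q\,ds&\le Ct^{-\frac{15}{16}+\frac{13}{16}+\frac18}\ell^{15}=C\ell^{15},\\
\int_I\|\nabla G\|_q\,ds&\le Ct^{\frac1{16}+\frac{13}{16}+\frac1{10}}=Ct^{39/40}.
\end{align*}
Also $\int_1^ts^{-15/16}\|Z\|_q\,ds\le C\ell$. The interval $[1,t]$ is covered by at most $C\ell$ dyadic intervals. Summing over them, we obtain \eqref{HypG} with $M_1=C$.
\medskip

{\it Step 5: The Wave Function.}
Lemma~\ref{Linear} now applies with $\delta=C\ve$. It gives
\begin{equation}\label{Imp1}
\|v\|_p+\ell^{-16}\|\nabla_\cA v\|_2\le C\ve,\qquad
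\|u\|_\infty\le C\ve t^{-81/80}\ell^{16}\le C\ve t^{-101/100}.
\end{equation}

Put $e(t)=\|K_A^{N/2}u\|_2$. By \eqref{Equiv} and \eqref{FieldE}, it is comparable to $\|u\|_{H^N}$. We insert \eqref{FieldE}, \eqref{DecayEB}, and \eqref{Imp1} into \eqref{TameE}, and use $\|u\|_{H^{N-1}}\le\|u\|_2^{1/N}\|u\|_{H^N}^{1-1/N}$. This gives
$$
\frac{de}{dt}\le Ct^{-1}\ve^{1/N}e^{1-1/N}+C\ve t^{-101/100}.
$$
Hence $\frac d{dt}(\ve+e)^{1/N}\le C\ve^{1/N}t^{-1}$, and so $\|u\|_{H^N}\le C\ve\ell^N$. Then \eqref{TameW} with the weight $\jb{x}$ gives $\|\jb{x}^Nu\|_2\le C\ve t^N\ell^N$. Thus
\begin{equation}\label{Imp2}
\|u\|_{H^N}+\|\mu^Nu\|_2\le C\ve\ell^N.
\end{equation}

Finally, \eqref{Eqv} implies $\pa_t|v|^2=-t^{-2}\nabla\cdot\ImPart(v^*\nabla_\cA v)$. Since $\|\jb{y}^{99}v\|_2\le\|\mu^Nu\|_2$, we get
$$
\frac d{dt}\|\jb{y}^{50}v\|_2^2\le Ct^{-2}\|\jb{y}^{99}v\|_2\|\nabla_\cA v\|_2\le C\ve^2t^{-2}\ell^{N+16}.
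$$
Therefore $\|\jb{y}^{50}v\|_2\le C\ve$. Together with \eqref{Imp1} and \eqref{Imp2}, this proves Proposition~\ref{Boot}.
\medskip

{\it Step 6: Global Existence and Decay.}
Choose $\ve_0$ so small that $\cN(1)<1$ and $C_0\ve_0\le1/2$. By continuity and Proposition~\ref{Boot}, we have $\cN\le C_0\ve$ on $[1,T^*)$, and all the estimates above hold there. By \eqref{FieldE} and \eqref{Imp2}, $n_N[u,A]$ is bounded on bounded intervals. So $T^*=\infty$ by Lemma~\ref{Local}.

By \eqref{Lin2}, $v(t)$ converges in $H^\theta$ for every $\theta<1$ to a limit $v_+$, and
\begin{equation}\label{Limit}
\|v(t)-v_+\|_2\le C\ve t^{-1/2}\ell^{32},\qquad \|v_+\|_2=\|u_0\|_2.
\end{equation}
In particular, for $2\le a<6$, the quantity $t^{3(1/2-1/a)}\|u\|_a=\|v\|_a$ is at most $C_a\ve$ and converges to $\|v_+\|_a$. With \eqref{DecayEB}, this proves (i). By \eqref{Sharp} and Fatou's lemma, we also have
\begin{equation}\label{LimitW}
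\|\jb{y}^2v_+\|_a\le C\ve,\qquad 2\le a\le5.
\end{equation}

By \eqref{Sharp} and \eqref{Small}, $\|j\|_2\le\|\mu\rho\|_2+\|\widetilde{\jmath}\,\|_2\le Ct^{-3/2}$. Duhamel's formula then gives the first assertion of (iii).
\medskip

{\it Step 7: The Phase Correction.}
Put $g(t,y)=t^3j(t,ty)$. We use \eqref{Dens}, \eqref{Sharp}, \eqref{Limit}, and \eqref{LimitW} to get
\begin{align}
&\bigl\||v|^2-|v_+|^2\bigr\|_{6/5}+\bigl\|g(t)-y|v_+|^2\bigr\|_{6/5}\nonumber\\
&\quad\le C\|v-v_+\|_2\bigl\|\jb{y}(|v|+|v_+|)\bigr\|_3+Ct^{-1}\|v\|_3\|\nabla_\cA v\|_2\le Ct^{-1/3}.\label{ConvJ}
\end{align}
Since $t\phi(t,ty)=(4\pi|y|)^{-1}*|v|^2$, the Hardy-Littlewood-Sobolev inequality yields
\begin{equation}\label{ConvPhi}
\|t\phi(t,t\,\cdot)-\phi_{v_+}\|_6\le Ct^{-1/3}.
\end{equation}

Let $A_{\rm f}$ be the free wave with data $(a_0,a_1)$. It is bounded in $L^2$, because $a_1\in L^{6/5}$. So $\|tA_{\rm f}(t,t\,\cdot)\|_2\le Ct^{-1/2}$. Rescaling Duhamel's formula, we have
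$$
tA(t,t\,\cdot)=tA_{\rm f}(t,t\,\cdot)+\int_{1/t}^1\frac{\sin\bigl((1-\nu)\omega\bigr)}{\omega}\,P\bigl[\nu^{-3}g(\nu t,\cdot/\nu)\bigr]\,d\nu.
$$
We compare this with \eqref{DefPot} and use \eqref{ConvJ}:
\begin{align}
\|tA(t,t\,\cdot)-A_{v_+}\|_2&\le Ct^{-1/2}+C\int_0^{1/t}\nu^{-1/2}d\nu+C\int_{1/t}^1\nu^{-1/2}(\nu t)^{-1/3}d\nu\nonumber\\
&\le Ct^{-1/3}.\label{ConvA}
\end{align}

From \eqref{ConvPhi} and \eqref{ConvA} we obtain
$$
\bigl\|\jb{y}^{-2}\bigl(tV(t)-\Lambda_{v_+}\bigr)\bigr\|_2\le Ct^{-1/3}.
$$
Dividing by $t$ and integrating, we find a real function $\Theta_+(y)$ such that
$$
\Theta(t)=\Lambda_{v_+}\log t+\Theta_++\vartheta(t),\qquad \|\jb{y}^{-2}\vartheta(t)\|_2\le Ct^{-1/3}.
$$
We set $\psi=e^{-i\Theta_+}v_+$. Then $|\psi|=|v_+|$, so $A_\psi=A_{v_+}$ and $\Lambda_\psi=\Lambda_{v_+}$. Thus \eqref{ConvA} is the second assertion of (iii). Also $\jb{y}|\psi|^2\in L^{6/5}$ by \eqref{LimitW}.

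By \eqref{Defv}, the norm in (ii) is at most $\|v-v_+\|_2+\|(e^{i\vartheta}-1)v_+\|_2$. Since $|e^{i\vartheta}-1|^2\le2|\vartheta|$, we have
$$
\|(e^{i\vartheta}-1)v_+\|_2^2\le2\|\jb{y}^{-2}\vartheta\|_2\|\jb{y}v_+\|_4^2\le C\ve^2t^{-1/3}.
$$
Together with \eqref{Limit}, this gives (ii), and Theorem~\ref{Main} is proved. \eop

\end{document}
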